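\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\ta}{\widetilde a}
\newcommand{\sfp}{\mathsf p}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Rs}{R_{\rm s}}
\newcommand{\Rtr}{R_{\rm tr}}
\DeclareMathOperator{\supp}{supp}
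\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Helmholtz $h$-FEM computes intensities without pollution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The error theory for the Helmholtz finite-element method of fixed degree $p$ requires $(hk)^{2p}C_{\rm sol}$ to be small, where $k$ is the wavenumber and $C_{\rm sol}\gtrsim k$ is the norm of the solution operator. Many computations instead use a fixed number of points per wavelength, and then the phase of the computed wave is wrong for large $k$. We prove that its intensity is nevertheless right.

We consider smooth variable coefficients and smooth Dirichlet obstacles in any dimension, truncation by a complex absorbing potential, and meshes that are periodic away from the boundary and unstructured near it. For every nontrapping problem, smallness of $hk$ alone implies that the Galerkin solution operator is $O(k)$, and that local averages of $|u|^2$ and the distribution of radiated power for an incident plane wave are computed to any prescribed accuracy, uniformly in $k$. For trapping problems in which almost every incident ray escapes, the result on radiated power holds in the mean over frequency, however large $C_{\rm sol}$ is. These quantities therefore cost $O(k^d)$ unknowns with the unmodified method, even for $p=1$. The proof writes the Galerkin method as a Helmholtz equation with a small self-adjoint nonlocal potential, and shows that this potential does not affect the transport of defect measures.
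\end{abstract}

\noindent\textbf{AMS subject classifications.} 35J05, 65N12, 65N30, 78A45, 81Q20.

\noindent\textbf{Key words.} Helmholtz, FEM, pollution effect, points per wavelength, defect measure, nontrapping.

\section{Introduction}

\subsection{Informal statement of the main result}

This paper is about the standard Galerkin finite-element method (FEM) for the Helmholtz equation when the polynomial degree $p$ and the product $hk$ of meshwidth and wavenumber are both held fixed as $k\to\infty$.

\begin{theorem}[Informal statement of the main result]\label{thm:informal}
Let $u$ solve the Helmholtz equation with smooth coefficients outside a smooth Dirichlet obstacle, truncated by a complex absorbing potential. Let $u_h$ be the Galerkin solution on a mesh that is periodic except within a bounded number of wavelengths of the obstacle and in the outer part of the absorbing layer. The following hold for all large $k$.
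\begin{enumerate}
\item[(i)] If the problem is nontrapping and
\begin{equation}\label{eq:ppw}
hk\ \text{ is small enough, independently of }k,
\end{equation}
then $u_h$ exists and is unique, and the discrete solution operator has norm $O(k)$.
\item[(ii)] If, in addition, the data launches a plane wave, then under \eqref{eq:ppw} the averaged intensity $\int\phi|u_h|^2$ differs from $\int\phi|u|^2$ by less than any prescribed tolerance. The same is true of the power radiated through a sphere around the scatterer, weighted by any smooth function.
\item[(iii)] The statement about radiated power also holds for trapping problems, in the mean over a window of wavenumbers of fixed length, provided that almost every incident ray escapes.
\end{enumerate}
\end{theorem}

In (ii) and (iii) the constant in \eqref{eq:ppw} depends on the tolerance, but not on $k$.

\subsection{The context and novelty of the main result}

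Galkowski and Spence \cite{GS} proved, for general meshes and general Helmholtz problems, that $u_h$ exists and has small relative error for oscillatory data if
\begin{equation}\label{eq:threshold}
(hk)^{2p}C_{\rm sol}\ \text{ is small enough.}
\end{equation}
This threshold goes back to Ihlenburg and Babu\v ska \cite{IB1,IB2}; see also \cite{Wu,DW} and the survey \cite{Acta}. On quasi-uniform meshes, \eqref{eq:threshold} costs $k^{d+d/(2p)}$ unknowns for nontrapping problems, and more under trapping. Dispersion analysis \cite{IB2,Ai} shows that the phase error on a uniform mesh is of order $k(hk)^{2p}$. One therefore cannot expect $u-u_h$ to be small under \eqref{eq:ppw}; this is the pollution effect \cite{BS}.

As far as we know, the published results on the standard FEM outside the range \eqref{eq:threshold} are of three kinds.
\begin{enumerate}
\item In one dimension, the method is stable under \eqref{eq:ppw} \cite{IB1,IB2,Sa}.
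\item In higher dimensions the Galerkin matrix is invertible on certain meshes \cite{BSTV} and, for $p=1$, on almost all meshes \cite{GMS}. These results do not bound the inverse.
\item The mesh can be coarsened away from trapping and in the absorbing layer \cite{AGS}. The number of points per wavelength in the physical region still grows with $k$.
\end{enumerate}
Theorem \ref{thm:informal} covers all small $hk$, in all dimensions, and its first two parts assume nothing about the rays beyond nontrapping and (for the second part) their uniqueness. It gives a precise sense in which the rule of a fixed number of points per wavelength is valid: pollution displaces the interference fringes, but it does not change where the energy goes.

That quadratic quantities can converge on coarser grids than the wave itself was shown by Markowich, Pietra, and Pohl \cite{MPP} for finite-difference discretisations of the time-dependent Schr\"odinger equation. Related work on Wigner measures on uniform or smoothly mapped grids includes \cite{Ma,MZ}. Here there are two further difficulties. The problem is stationary, so no conservation law supplies a bound on $u_h$. Moreover, a periodic mesh cannot fit a curved obstacle, and the irregular layer of elements next to the obstacle interacts with glancing waves over many wavelengths.

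The proof has three steps.
\begin{enumerate}
\item Following \cite{GS}, we add a smoothing operator to make the form coercive. We use this to show that an iterate $w$ of $u_h$ (in the sense of Sloan \cite{Sl}) solves $(P+K)w=\widetilde F$, where $P$ is the Helmholtz operator and $K$ is self-adjoint, small with $hk$, and local on the scale of a wavelength (\S\ref{sec:K}). A perturbation argument would need $\|K\|\ll k^{-1}$. Energy transport only needs \emph{commutators} with $K$ to be $\ll k^{-1}$, and periodicity gives this away from the boundary.
\item We bound the energy in the irregular layer using a multiplier of Morawetz type \cite{Mo}. The multiplier is built from the velocity operator of $P+K$, because the one built from $P$ is not positive enough near glancing (\S\ref{sec:bounds}).
\item We show that defect measures of Galerkin solutions follow the exact rays (\S\ref{sec:measure}). This step adapts arguments for the continuous problem from \cite{GL,Bu,GSW}. Limit measures for concentrated sources in the continuous problem were computed in \cite{BCKP,Ro}.
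\end{enumerate}

\subsection{Statement of the main results}\label{sec:statement}

\paragraph{The Helmholtz problem.}
Fix $d\ge2$ and $0<R_0<\Rs<R_1<R_2<\Rtr$, and let $B_R=\{|x|<R\}$. Let $\Omega_-\Subset B_{R_0}$ be open, possibly empty, with smooth boundary $\Gamma$, and with $\Omega_+:=\R^d\setminus\overline{\Omega_-}$ connected. Let $A$ (real, symmetric, positive definite) and $n>0$ be smooth on $\R^d$, with $A-I$ and $n-1$ supported in $B_{R_0}$. Let $W\geq0$ be smooth and constant outside a compact set, with $\{W>0\}=\{|x|>R_1\}$. Then $\sqrt W$ is Lipschitz. Put $\Omega:=\Omega_+\cap B_{\Rtr}$, $\hbar:=k^{-1}$, and
\[
P:=-\hbar^2\nabla\cdot(A\nabla)-n,\qquad
a(u,v):=\int\hbar^2A\nabla u\cdot\overline{\nabla v}-(n+iW)u\overline v .
\]
Thus the radiation condition is approximated by the complex absorbing potential $W$, as in \cite{RM,GMS}. Functions in $H^1_0(\Omega)$ are extended by zero. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and norm of $L^2(\R^d)$, and $\|v\|_{H^m_k}^2:=\sum_{|\alpha|\le m}\|(\hbar\partial)^\alpha v\|^2_{L^2(\Omega)}$. Given $f$, the solution $u\in H^1_0(\Omega)$ and its Galerkin approximation $u_h\in\cV_h\subset H^1_0(\Omega)$ satisfy
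\begin{equation}\label{eq:problem}
a(u,v)=\la f,v\ra\ \text{ for all }v\in H^1_0(\Omega),\qquad a(u_h,v_h)=\la f,v_h\ra\ \text{ for all }v_h\in\cV_h .
\end{equation}

\paragraph{The finite-element spaces.}
Fix $C_0>0$ and a basis $\mathbf v_1,\dots,\mathbf v_d$ of $\R^d$, and let $Z:=\overline{\Omega_-}\cup\{|x|\ge R_2\}$.

\begin{assumption}\label{ass:mesh}
$\cV_h$ is finite dimensional, and its members are continuous and vanish outside a union of non-overlapping elements $T\subset\overline\Omega$ of diameter at most $h\le\hbar$. Furthermore:
\begin{enumerate}
\item[(M1)] $\min_{v_h\in\cV_h}\|v-v_h\|_{H^1_k}\le C_0(hk)^{1/2}\|v\|_{H^2_k}$ for all $v\in H^2(\Omega)\cap H^1_0(\Omega)$.
\item[(M2)] For every real Lipschitz $\omega$ and $v_h\in\cV_h$ there is $I_h(\omega v_h)\in\cV_h$ such that $\varrho:=\omega v_h-I_h(\omega v_h)$ satisfies, on every element,
\[
h^{-1}\|\varrho\|_{L^2(T)}+\|\nabla\varrho\|_{L^2(T)}\le C_0\|\nabla\omega\|_{L^\infty(T)}\|v_h\|_{L^2(T)}.
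\]
\item[(M3)] There is $0<\ell\le C_0h$ with the following property. If $\mathbf v\in\ell(\mathbb Z\mathbf v_1+\dots+\mathbb Z\mathbf v_d)$, $v_h\in\cV_h$, and both $v_h$ and $v_h(\cdot+\mathbf v)$ are supported in $\{\dist(x,Z)>C_0\hbar\}$, then $v_h(\cdot+\mathbf v)\in\cV_h$.
\end{enumerate}
\end{assumption}

\begin{example}\label{ex:mesh}
Lagrange elements of fixed degree on shape-regular, possibly curved, meshes satisfy (M2) with $I_h$ the nodal interpolant: subtract from $\omega$ its value at a point of $T$ and use an inverse estimate (cf.\ \cite{NS}). Property (M3) holds if the mesh agrees with a mesh of period $O(h)$ at distance more than $O(\hbar)$ from $Z$. Nothing is required of the arrangement of the remaining elements. Fitted meshes satisfy (M1) with $hk$ in place of $(hk)^{1/2}$.

The staircase mesh, formed by those elements of a periodic mesh that lie in $\overline\Omega$, also satisfies (M1). Indeed, by the Poincar\'e and trace inequalities, cutting $v$ off in a boundary layer of width $O(h)$ costs $C(hk)^{1/2}\|v\|_{H^2_k}$. Hence admissible spaces of dimension $O(h^{-d})$ exist for every obstacle.
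\end{example}

\paragraph{Rays and the incident wave.}
Let $\sfp(x,\xi):=A(x)\xi\cdot\xi-n(x)$ and $\cS:=\{\sfp=0,\ x\in\overline{\Omega_+}\}$. A \emph{ray} is a generalised bicharacteristic of $\sfp/n$ in $\cS$ \cite{MS}, \cite[Definition 24.3.7]{Ho}. The problem is \emph{nontrapping} if there is $\mathsf T$ such that every ray starting over $\overline{B_{R_1}}$ is outside $\overline{B_{R_1}}$ at all times $s\geq\mathsf T$. It has \emph{finite contact} if no bicharacteristic in $\cS$ is tangent to $\Gamma$ to infinite order. In that case each ray is determined by any one of its points \cite[\S24.3]{Ho}, and we write $\varphi_s$ for the resulting flow.

Write $x=(x_1,x')$; the direction $e_1$ need not be related to the mesh. Fix $b\in C_c^\infty(\R^{d-1})$ with $\Sigma:=\{-\Rs\}\times\supp b\subset B_{R_1}$. Fix a Schwartz function $g$ whose Fourier transform $\widehat g(\xi_1)=\int e^{-i\zeta\xi_1}g(\zeta)\,d\zeta$ is compactly supported in $(0,\infty)$, with $\widehat g(1)=-2i$. Let
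\begin{equation}\label{eq:source}
f^I(x):=b(x')\,g\big(k(x_1+\Rs)\big).
\end{equation}
The outgoing solution of $-v''-v=g$ tends to $0$ at $-\infty$ and is asymptotic to $e^{i\zeta}$ at $+\infty$. So $f^I$ is a source about one wavelength thick that launches the wave $b(x')e^{ik(x_1+\Rs)}$ to the right. If $b=1$ on $\{|x'|\le R_0\}$, the scatterer is lit by a plane wave of unit amplitude.

For real $\phi\in C^\infty(\R^d)$, the averaged intensity and the weighted radiated power are
\[
\cI_\phi(u):=\int\phi|u|^2,\qquad \cP_\phi(u):=k\int\phi W|u|^2 .
\]
The second is measured as the power absorbed by the layer. Let $x(s;x')$ be the position at time $s$ on the ray issued from $((-\Rs,x'),e_1)$, and let $s_*(x')\in(0,\infty]$ be the time at which it reaches $|x|=R_1$. For $\gamma\ge0$ define
\begin{align*}
\cI_\phi^\gamma&:=2\int|b(x')|^2\int_0^{s_*}e^{-2\gamma s}\,\frac\phi n\big(x(s;x')\big)\,ds\,dx',\\
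\cP_\phi^\gamma&:=\int_{\{s_*<\infty\}}|b(x')|^2e^{-2\gamma s_*}\phi\big(x(s_*;x')\big)\,dx'.
\end{align*}
The numbers $\cI^0_\phi$ and $\cP^0_\phi$ are the predictions of geometric optics for the untruncated scattering problem; they do not involve the values of $W$.

\paragraph{The results.}
In all three theorems $\cV_h$ is any space satisfying Assumption \ref{ass:mesh}. The constants depend on $C_0$, the $\mathbf v_j$, and the data fixed above, but not otherwise on $\cV_h$.

\begin{theorem}[Stability with a fixed number of points per wavelength]\label{thm:stab}
Suppose that the problem is nontrapping. There are $k_0,c,C>0$ such that, if $k\ge k_0$ and $hk\le c$, then for every $f\in L^2(\Omega)$ the Galerkin solution exists, is unique, and satisfies
\begin{equation}\label{eq:stab}
\|u_h\|_{H^1_k}\le Ck\|f\| .
\end{equation}
If also $\min_{v_h}\|v-v_h\|_{H^1_k}\le C_0(hk)^m\|v\|_{H^{m+1}_k}$ for $m\in\{1,p\}$ and $v\in H^{m+1}(\Omega)\cap H^1_0(\Omega)$, then, with $C$ now depending on $p$,
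\begin{equation}\label{eq:error}
\begin{aligned}
\|u-u_h\|_{H^1_k}&\le C\big(1+k(hk)^p\big)\min_{v_h\in\cV_h}\|u-v_h\|_{H^1_k},\\
\|u-u_h\|&\le C\big(hk+k(hk)^p\big)\min_{v_h\in\cV_h}\|u-v_h\|_{H^1_k}.
\end{aligned}
\end{equation}
\end{theorem}

The bounds \eqref{eq:error} are those of \cite[Theorem 1.1]{GS}, now without the condition \eqref{eq:threshold}.

\begin{theorem}[Intensities are free of pollution]\label{thm:int}
Suppose that the problem is nontrapping and has finite contact, and let $f=f^I$. Given $\phi$ and $\eta>0$, there are $k_0,c>0$ such that, if $k\ge k_0$ and $hk\le c$, then
\[
|\cI_\phi(u_h)-\cI_\phi(u)|+|\cP_\phi(u_h)-\cP_\phi(u)|\le\eta .
\]
More precisely, $(\cI_\phi,\cP_\phi)$ evaluated at either $u$ or $u_h$ tends to $(\cI^0_\phi,\cP^0_\phi)$ whenever $k\to\infty$ and $hk\to0$, however slowly.
\end{theorem}

Since the limits are independent of $k$, this is a statement about relative errors. To treat trapping, let $u^z$ and $u_h^z$ solve \eqref{eq:problem} with $f=f^I$ and with $a$ replaced by
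\[
a^z(u,v):=a(u,v)-\hbar z\la nu,v\ra .
\]
For real $z=\lambda$ this is a frequency sweep: the wavenumber is $(k^2+\lambda k)^{1/2}\approx k+\lambda/2$, while the mesh, the absorbing term, and the load stay fixed.

\begin{theorem}[Radiated power under trapping]\label{thm:trap}
Suppose that the problem has finite contact and that $s_*(x')<\infty$ for almost every $x'\in\supp b$. Then $u^\lambda$ and $u_h^\lambda$ exist and are unique for all but finitely many $\lambda\in[0,1]$. Given $\phi$ and $\eta>0$, there are $k_0,c>0$ such that, if $k\geq k_0$ and $hk\le c$, then
\[
\int_0^1\big|\cP_\phi(u_h^\lambda)-\cP_\phi(u^\lambda)\big|\,d\lambda\le\eta .
\]
\end{theorem}

Theorem \ref{thm:trap} allows stable trapping, for which $C_{\rm sol}$ can be exponentially large.

\begin{remark}[Scope]
The class of problems is invariant under diffeomorphisms that equal the identity outside a compact subset of $B_{R_0}$. The theorems therefore also hold on the images of admissible meshes under any fixed such map. The constant $c$ comes from a compactness argument, and we obtain no rate in terms of $\eta$. We make no claim for Neumann or penetrable obstacles, for other truncations, or for fully unstructured meshes. Some structure is presumably needed, since a mesh modulated with period half a wavelength should act as a Bragg mirror.
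\end{remark}

\section{The Galerkin method as a perturbed Helmholtz equation}\label{sec:K}

From here until \S\ref{sec:proofs} we work along a sequence of wavenumbers and spaces with $\hbar\to0$ and
\[
\e:=(hk)^{1/4}\to0 .
\]
Each estimate is asserted for all sufficiently late terms of the sequence; for a family of estimates indexed by $N$, how late may depend on $N$. We allow $\cV_h=H^1_0(\Omega)$, with $h=0$, so that everything also applies to exact solutions. We write $D=-i\partial$ and $\la t\ra=(1+|t|^2)^{1/2}$, and use the semiclassical calculus as in \cite{Zw}.

\subsection{Operators that are local on the scale of a wavelength}

A \emph{weight} is a function $\omega>0$, possibly depending on $\hbar$, such that $\omega(x)\le C\omega(x')\la(x-x')/\hbar\ra^C$ uniformly. Let $1_x$ be the indicator function of the ball $B(x,\hbar)$. For an operator $L$ on $L^2(\R^d)$ we write $L=\cO(\omega)$ if, for every $N$,
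\[
\|1_xL1_{x'}\|\le C_N\,\omega(x)\la(x-x')/\hbar\ra^{-N}\quad\text{for all }x,x'.
\]
Covering $\R^d$ by such balls and using Schur's test gives the following facts (cf.\ \cite{Ja}). If $L=\cO(\omega)$ and $L'=\cO(\omega')$, then $L^*=\cO(\omega)$, $LL'=\cO(\omega\omega')$, and
\begin{equation}\label{eq:schur}
\|\omega'Lv\|\le C\|\omega\omega'v\|.
\end{equation}
If $L=\cO(\e)$, then $(I+L)^{-1}=\cO(1)$, by a Neumann series for each fixed $N$. If $L=\cO(1)$, then $\|\chi L\chi'\|=O(\hbar^\infty)$ for bounded $\chi,\chi'$ whose supports are a fixed distance apart. The weight that records where the mesh may be irregular is
\[
\Lambda(x):=\hbar+\la\dist(x,Z)/\hbar\ra^{-4}.
\]

\subsection{Construction of the perturbation}

Choose $\psi\in C_c^\infty(\R^d;[0,\infty))$ with $A_{\min}|\xi|^2-n_{\max}+\psi(\xi)\ge c\la\xi\ra^2$, where $A_{\min}$ is a lower bound for the eigenvalues of $A$ and $n_{\max}=\sup n$. Let $S:=\psi(\hbar D)$. Then $S=\cO(1)$, and
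\[
\ta(u,v):=\int\big(\hbar^2A\nabla u\cdot\overline{\nabla v}-nu\overline v\big)+\la Su,v\ra
\]
is Hermitian, and continuous and coercive on $H^1(\R^d)$ in the $k$-weighted norm. The operator $S$ plays the role of the regularising operator of \cite{GS}; we take a Fourier multiplier so that it commutes with translations. Define $\cR f\in H^1_0(\Omega)$ and $\cR_hf\in\cV_h$ by $\ta(\cR f,v)=\la f,v\ra$ and $\ta(\cR_hf,v_h)=\la f,v_h\ra$ for all test functions in the respective spaces. Let $E:=\cR-\cR_h$. All three operators are self-adjoint on $L^2(\R^d)$.

\begin{lemma}\label{lem:decay}
The operators $\cR$, $\cR_h$, $\hbar\nabla\cR$, $\hbar\nabla\cR_h$ are $\cO(1)$. Moreover $\|E\|_{L^2\to H^1_k}\le C\e^2$, and $E$ and $\hbar\nabla E$ are $\cO(\e)$.
\end{lemma}

\begin{proof}
Let $v=\cR_hf$ and $\omega=(1+\delta|x-x_0|/\hbar)^N$ with $0<\delta<1$. Then $|\hbar\nabla\omega|\le N\delta\omega$, and $\|S-\omega S\omega^{-1}\|\le C_N\delta$ by Schur's test. Hence
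\[
c\|\omega v\|_{H^1_k}^2\le\ta(\omega v,\omega v)\le\Re\ta(v,\omega^2v)+C_N\delta\|\omega v\|^2 .
\]
By (M2), $\varrho=\omega^2v-I_h(\omega^2v)$ satisfies $\|\omega^{-1}\varrho\|+\|\omega^{-1}\hbar\nabla\varrho\|\le C_N\delta\|\omega v\|$. Therefore
\[
|\ta(v,\omega^2v)|=|\la f,\omega^2v-\varrho\ra+\ta(v,\varrho)|\le C_N\|\omega f\|\|\omega v\|+C_N\delta\|\omega v\|^2_{H^1_k}.
\]
For $\delta$ small depending on $N$, we get $\|\omega v\|_{H^1_k}\le C_N\|\omega f\|$. Taking $f$ supported in $B(x_0,\hbar)$ gives the claims for $\cR_h$. The proof for $\cR$ is the same with $\varrho=0$.

Since $P\cR f=f-S\cR f$ in $\Omega$, elliptic regularity gives $\|\cR f\|_{H^2_k}\le C\|f\|$. C\'ea's lemma and (M1) then give $\|E\|_{L^2\to H^1_k}\le C\e^2$. The last claim is the geometric mean of this bound and the $\cO(1)$ bounds.
\end{proof}

Define
\[
G:=(I+ES)^{-1}E=E(I+SE)^{-1},\qquad K:=SGS.
\]
Both are self-adjoint and $\cO(\e)$.

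\begin{lemma}[The perturbed equation]\label{lem:eq}
Suppose that $u_h\in\cV_h$ satisfies $a^z(u_h,v_h)=\la f,v_h\ra$ for all $v_h\in\cV_h$. Let $F:=f+(iW+\hbar zn)u_h$ and $w:=\cR(F+Su_h)\in H^2(\Omega)\cap H^1_0(\Omega)$. Then
\begin{gather}
w-u_h=E(F+Su_h)=G(F+Sw),\label{eq:wu}\\
(P+K)w=\widetilde F:=(I-SG)F\quad\text{in }\Omega.\label{eq:PK}
\end{gather}
\end{lemma}

\begin{proof}
The Galerkin equations say that $u_h=\cR_h(F+Su_h)$, which gives the first equality in \eqref{eq:wu}. Thus $(I+ES)(w-u_h)=E(F+Sw)$, which gives the second. Finally $Pw+S(w-u_h)=F$ in $\Omega$; now substitute \eqref{eq:wu}.
\end{proof}

\subsection{Commutator bounds}

\begin{lemma}\label{lem:translate}
Let $Uv:=v(\cdot+\mathbf v)$, where $\mathbf v$ is a lattice vector as in (M3) with $|\mathbf v|\le\hbar$. Then $[U,G]=\cO(\e\Lambda)$.
\end{lemma}

\begin{proof}
Let $E'':=UEU^{-1}$. Since $U$ commutes with $S$,
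\[
UGU^{-1}-G=(I+E''S)^{-1}(E''-E)(I+SE)^{-1},
\]
so it suffices to prove that $E''-E=\cO(\e\Lambda)$. The operator $E''$ is the analogue of $E$ for the translated coefficients and the translated spaces. Let $\ta'$, $\cR'$, $\cR_h'$, $E'$ correspond to the translated coefficients and the original spaces. Lemma \ref{lem:decay} applies to these too.

\emph{Changing the coefficients.} The form $\mathfrak b:=\ta'-\ta$ has coefficients of size $O(\hbar)$. We have $\la(\cR'-\cR)f,f'\ra=-\mathfrak b(\cR'f,\cR f')$, and similarly for $\cR_h$. Subtracting,
\[
\la(E'-E)f,f'\ra=-\mathfrak b(E'f,\cR f')-\mathfrak b(\cR_h'f,Ef').
\]
By Lemma \ref{lem:decay}, $E'-E=\cO(\e\hbar)$.

\emph{Changing the spaces.} Let $f$ be supported in $B(x',\hbar)$, where $\dist(x',Z)=\mathsf D\hbar$ and $\mathsf D$ exceeds a large constant. Let $v_1\in\cV_h$ and $v_2\in U\cV_h$ be the Galerkin solutions for $\ta'$ with data $f$. Let $\chi$ be a cutoff equal to $1$ on $B(x',\mathsf D\hbar/4)$, supported in $B(x',\mathsf D\hbar/2)$, with $|\hbar\nabla\chi|\le C$. Let $v_j^\circ$ be the interpolant of $\chi v_j$ given by (M2) in the space containing $v_j$. By (M2), $v_j^\circ$ is supported within distance $h$ of $\supp\chi$; so by (M3) it belongs to both spaces. By (M2) and Lemma \ref{lem:decay}, $\|v_j-v_j^\circ\|_{H^1_k}\le C_N\mathsf D^{-N}\|f\|$. Since $\ta'(v_1-v_2,v_1^\circ-v_2^\circ)=0$, coercivity gives $\|v_1-v_2\|\le C_N\mathsf D^{-N}\|f\|$.

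The same argument, with $v_j^\circ=\chi v_j$, applies to $H^1_0(\Omega)$ and its translate. Hence, for all $x,x'$,
\[
\|1_x(E''-E')1_{x'}\|\le C_N\min\Big\{\e^2,\ \la\dist(x',Z)/\hbar\ra^{-N},\ \la(x-x')/\hbar\ra^{-N}\Big\}.
\]
The geometric mean with exponents $\frac12,\frac14,\frac14$ gives $E''-E'=\cO(\e\Lambda)$.
\end{proof}

\begin{definition}
We write $L\in\cK(\delta)$ if $L$ has a smooth kernel such that, for all $\alpha,\beta,N$,
\[
\big|(\hbar\partial_x)^\alpha(\hbar\partial_{x'})^\beta L(x,x')\big|\le C_{\alpha\beta N}\,\delta\,\hbar^{-d}\la(x-x')/\hbar\ra^{-N},
\]
and the kernels $-i\hbar(\partial_{x_j}+\partial_{x_j'})L(x,x')$ of $[\hbar D_j,L]$ satisfy the same bounds with $\delta$ replaced by $\delta\Lambda(x)$.
\end{definition}

Since $\Lambda\geq\hbar$, the class $\cK(1)$ contains $\Op(q)$ for $q\in C_c^\infty(T^*\R^d)$, and $\theta(\hbar D)$ for $\theta\in C_c^\infty(\R^d)$.

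\begin{lemma}\label{lem:class}
If $\theta_1,\theta_2\in C_c^\infty(\R^d)$, then $L:=\theta_1(\hbar D)G\theta_2(\hbar D)\in\cK(\e)$. In particular, $K\in\cK(\e)$.
\end{lemma}

\begin{proof}
Composing an $\cO(\omega)$ operator on both sides with such multipliers gives a smooth kernel with the stated pointwise bounds, with $\omega(x)$ in place of $\delta$. It remains to treat $[\hbar D_j,L]$.

Because $\ell/\hbar\to0$, we can choose a multiple $\mathbf v$ of $\ell\mathbf v_j$ with $c\hbar\le|\mathbf v|\le2c\hbar$. Here $c\le\frac12$ is fixed so small that $|\mathbf v\cdot\xi|\le\hbar$ on $\supp\theta_1\cup\supp\theta_2$. Let $\sum_mc_me^{imt}$ be a smooth $2\pi$-periodic function equal to $t$ on $[-1,1]$. As $U=e^{i\mathbf v\cdot D}$,
\[
[\mathbf v\cdot D,L]=\theta_1(\hbar D)\sum_mc_m[U^m,G]\,\theta_2(\hbar D).
\]
By Lemma \ref{lem:translate} and telescoping, $[U^m,G]=\cO(\e\Lambda)$, with each constant growing polynomially in $m$. The $c_m$ decay rapidly, so the sum is $\cO(\e\Lambda)$. Since the $\mathbf v_j$ form a basis, the result follows.
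\end{proof}

\begin{lemma}\label{lem:comm}
Let $L\in\cK(\delta)$ and $L'\in\cK(\delta')$.
\begin{enumerate}
\item[(a)] $LL'\in\cK(\delta\delta')$ and $[L,L']=\cO(\delta\delta'\Lambda)$.
\item[(b)] If $Q=\sum_{|\alpha|\le2}c_\alpha(x)(\hbar D)^\alpha$ and the $c_\alpha$ are bounded with all derivatives, then $[Q,L]=\cO(\delta\Lambda)$.
\item[(c)] If $\chi$ is Lipschitz, then $[\chi,L]=\cO(\delta\hbar)$. If $\chi$ is bounded with all derivatives, then $[\chi,L]\in\cK(\delta\hbar)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim follows from the Leibniz rule. For the second, write $L(x,x')=\hbar^{-d}\mathsf l(x,(x-x')/\hbar)$, so that $|\hbar\partial_x\mathsf l(x,\mathsf z)|\le C_N\delta\Lambda(x)\la\mathsf z\ra^{-N}$, and similarly for $L'$. The function corresponding to $LL'$ is
\[
\int\mathsf l(x,\mathsf z')\,\mathsf l'(x-\hbar\mathsf z',\mathsf z-\mathsf z')\,d\mathsf z'=\big(\mathsf l(x,\cdot)*\mathsf l'(x,\cdot)\big)(\mathsf z)+O\big(\delta\delta'\Lambda(x)\la\mathsf z\ra^{-N}\big).
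\]
The convolution is unchanged when $L$ and $L'$ are swapped.

(b) Up to terms that are $\cO(\delta\hbar)$, the kernel of $[Q,L]$ is $\sum c_\alpha(x)\big((\hbar D_x)^\alpha-(-\hbar D_{x'})^\alpha\big)L(x,x')$. Each difference is a sum of terms containing a factor $\hbar(D_{x_j}+D_{x_j'})$.

(c) The kernel of $[\chi,L]$ is $(\chi(x)-\chi(x'))L(x,x')$, and the bounds follow by differentiating it.
\end{proof}

\section{Bounds near the obstacle and near the source}\label{sec:bounds}

\subsection{A Morawetz estimate for $P+K$}

Let $t\in C^\infty(\R^d)$ be positive in $\Omega_+$, negative in $\Omega_-$, constant outside a compact set, and equal to the signed distance to $\Gamma$ for the metric $A^{-1}$ on a collar $\mathcal N\Subset B_{R_0}$ of $\Gamma$. Thus $A\nabla t\cdot\nabla t=1$ on $\mathcal N$. Let $y:=t/\hbar$ and $\partial_t:=A\nabla t\cdot\nabla$, and give $\Gamma$ the surface measure for which $dx=dt\,dS$ on $\Gamma$.

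\begin{lemma}[Energy in the boundary layer]\label{lem:morawetz}
Let $v\in H^2(\Omega)\cap H^1_0(\Omega)$ be supported in $\mathcal N$. Then
\[
\|\la y\ra^{-2}v\|^2+\hbar\|\hbar\partial_tv\|^2_{L^2(\Gamma)}\le C\hbar\|v\|^2_{H^1_k}+C\|(P+K)v\|_{L^2(\Omega_+)}\|v\|_{H^1_k}.
\]
\end{lemma}

\begin{proof}
Let $P_K:=P+K$. Define the velocity operator $V:=\frac i2[P_K,y]=V_P+V_K$, where
\[
V_P=-i\hbar\big(\partial_t+\tfrac12\nabla\cdot(A\nabla t)\big),\qquad V_K=\tfrac i2[K,y]\in\cK(\e),
\]
the last by Lemma \ref{lem:comm}(c). Both are symmetric. Put
\[
X:=\|(1+y)^{-1}Vv\|_{L^2(\Omega_+)},\qquad Y:=\|(1+y)^{-2}v\|_{L^2(\Omega_+)}.
\]
In $\Omega_-$ we have $Vv=V_Kv$. By \eqref{eq:schur} with the weight $\la\max(y,0)\ra^{-2}$,
\begin{equation}\label{eq:inside}
\|V_Kv\|_{L^2(\Omega_-)}+\|Kv\|_{L^2(\Omega_-)}\le C\e Y .
\end{equation}

\emph{Step 1: a Hardy inequality for $V$.} Let $\widetilde m=\widetilde m(y)$ be smooth, equal to $(1+y)^{-3}$ for $y\geq0$, and constant for $y\le-1$. On $\mathcal N$ we have $i[V_P,\widetilde m]=\widetilde m'$, and from its kernel $[V_K,\widetilde m]=\cO(\e\la y\ra^{-4})$. The identity $\la i[V,\widetilde m]v,v\ra=2\Im\la Vv,\widetilde mv\ra$ then gives $(3-C\e)Y^2\le2XY$. That is,
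\begin{equation}\label{eq:hardy}
Y\le(\tfrac23+C\e)X .
\end{equation}

\emph{Step 2: the multiplier identity.} Let $m=m(y)$ be smooth and nondecreasing, equal to $2-(1+y)^{-1}$ for $y\geq0$, and constant for $y\le-1$. Let $M:=\frac12(mV+Vm)=M_P+M_K$. For $v\in C_c^\infty(\R^d)$,
\begin{equation}\label{eq:algebra}
2\Im\la P_Kv,Mv\ra=\Re\la Vv,i[P_K,m]v\ra+\Re\la i[P_K,V]v,mv\ra ,
\end{equation}
and this holds separately for each of the four pairs $(P,V_P)$, $(P,V_K)$, $(K,V_P)$, $(K,V_K)$ in place of $(P_K,V)$.

For the last three pairs, it extends by continuity to $v\in H^1(\R^d)$, since $K$ and $V_K$ are smoothing. Here $Pv$ is a distribution on $\R^d$; for our $v$ it is the sum of the function $1_{\Omega_+}Pv$ and the layer $-\hbar^2(\partial_tv)\,dS$. For the first pair, we integrate by parts in $\Omega_+$ instead. This gives the Rellich identity, which is \eqref{eq:algebra} with the left-hand side integrated over $\Omega_+$ and with the extra term $\hbar\,m(0)\|\hbar\partial_tv\|^2_{L^2(\Gamma)}$ on the right. Adding the four identities,
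\begin{equation}\label{eq:morid}
2\Im\la P_Kv,Mv\ra_{\Omega_+}=\Re\la Vv,i[P_K,m]v\ra+\Re\la i[P_K,V]v,mv\ra+\hbar\|\hbar\partial_tv\|^2_{L^2(\Gamma)}+\mathcal E,
\end{equation}
where $\mathcal E=2\Im\big(\hbar^2\la\partial_tv,M_Kv\ra_\Gamma-\la Kv,M_Kv\ra_{\Omega_-}\big)$. The kernel bounds for $V_K$ give $\|M_Kv\|_{L^2(\Gamma)}\le C\e\hbar^{-1/2}Y$. Together with \eqref{eq:inside} and its analogue for $M_K$, this shows that
\[
|\mathcal E|\le C\e\big(\hbar\|\hbar\partial_tv\|^2_{L^2(\Gamma)}+Y^2\big).
\]

\emph{Step 3: positivity.} On $\mathcal N$ we have $i[P,m]=2m'V_P-im''$. The operator $L:=i[K,m]-2m'V_K$ has kernel
\[
iK(x,x')\big(m(y')-m(y)-m'(y)(y'-y)\big),\qquad y=y(x),\ y'=y(x'),
\]
so $L=\cO(\e\la y\ra^{-3})$. Thus $i[P_K,m]v=2m'Vv-im''v+Lv$. Now $m'\geq0$ everywhere, and $m'=(1+y)^{-2}$, $|m''|=2(1+y)^{-3}$ for $y\geq0$. Using \eqref{eq:inside} and then \eqref{eq:hardy},
\[
\Re\la Vv,i[P_K,m]v\ra\ge2X^2-2XY-C\e(X+Y)Y\ge(\tfrac23-C\e)X^2\ge Y^2 .
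\]

The commutator $[P,V_P]$ is $\hbar$ times a semiclassical differential operator of order two. The other three parts of $[P_K,V]$ are $\cO(\e\Lambda)$ by Lemma \ref{lem:comm}(a) and (b), and $\Lambda\le C(\hbar+\la y\ra^{-4})$ on $\mathcal N$. Hence
\[
|\la i[P_K,V]v,mv\ra|\le C\hbar\|v\|^2_{H^1_k}+C\e Y^2 .
\]
Inserting these bounds in \eqref{eq:morid}, absorbing the terms containing $\e$, and using $\|Mv\|\le C\|v\|_{H^1_k}$ completes the proof.
\end{proof}

\subsection{Bounds on sequences of Galerkin solutions}

\begin{assumption}\label{ass:seq}
The functions $u_h\in\cV_h$ satisfy $\|u_h\|\le C$ and
\[
a^z(u_h,v_h)=\la\kappa f^I+f_0,v_h\ra\quad\text{for all }v_h\in\cV_h,
\]
where $\|f_0\|=o(\hbar)$, $\kappa\to\kappa_0\in\mathbb C$, $\Im z\geq0$, and $z\to z_0\in\mathbb C$. We put $\gamma:=\Im z_0$.
\end{assumption}

This assumption is in force until the end of \S\ref{sec:measure}. Let $F,\widetilde F,w$ be as in Lemma \ref{lem:eq}. Then $\|F\|\le C$, so
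\begin{equation}\label{eq:basic}
\|w\|_{H^1_k}\le C,\qquad\|w-u_h\|_{H^1_k}\le C\e .
\end{equation}

We first look at $w$ near the source. Let $\zeta:=k(x_1+\Rs)$, so that $\|\la\zeta\ra^Nf^I\|\le C_N\hbar^{1/2}$. Choose the following real smooth functions:
\begin{itemize}
\item $\chi_\Sigma$, compactly supported in $B_{R_1}\cap\{x_1<-R_0\}$ and equal to $1$ near $\Sigma$;
\item $\beta$, compactly supported in $\{\xi_1>0,\ |\xi'|<\frac12\}$ and equal to $1$ near $\supp\widehat g\times\{0\}$;
\item $\rho(\xi')$, compactly supported and equal to $(1-|\xi'|^2)^{1/2}$ for $|\xi'|\le\frac12$;
\item $\alpha(\xi)$, compactly supported and equal to $(\xi_1+\rho(\xi'))^{-1/2}$ near $\supp\beta$.
\end{itemize}
Put $B:=\beta(\hbar D)\chi_\Sigma$ and $v:=(\beta/\alpha)(\hbar D)\chi_\Sigma w$, so that $Bw=\alpha(\hbar D)v$. Each of $Bf^I$, $B^*f^I$, $\beta(\hbar D)f^I$ equals $f^I+O(\hbar^\infty)$. Let $\mathsf N(\zeta_0)$ be the $L^2(\R^{d-1})$ norm of $v$ on the hyperplane $\zeta=\zeta_0$.

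\begin{lemma}[Energy near the source]\label{lem:source}
With $K':=\alpha(\hbar D)K\alpha(\hbar D)$,
\begin{equation}\label{eq:oneway}
\big(\hbar D_1-\rho(\hbar D')+K'\big)v=\kappa\,\alpha(\hbar D)f^I+f_1+f_2,
\end{equation}
where $\|\la\zeta\ra^2f_1\|\le C\e\hbar^{1/2}$ and $\|f_2\|\le C\hbar$. Moreover $\sup\mathsf N\le C$, and
\begin{equation}\label{eq:upstream}
\mathsf N(\zeta_0)^2\le C\big(\e+\la\zeta_0\ra^{-1}+\|1_{\zeta<0}v\|\big)\quad\text{for }\zeta_0\le0 .
\end{equation}
Finally, for $L\in\cK(\delta)$ with $\delta\le1$,
\begin{equation}\label{eq:pair}
\la Lf^I,w\ra=\la\alpha(\hbar D)Lf^I,v\ra+o(\hbar)=O(\delta\hbar)+o(\hbar).
\end{equation}
\end{lemma}

\begin{proof}
Since $\Lambda\le C\hbar$ near $\supp\chi_\Sigma$, Lemma \ref{lem:comm}(a) shows that $[L,B]$ and $[L,B^*]$ have norm $O(\hbar)$ for every $L\in\cK(1)$. We have $(\xi_1-\rho)\beta/\alpha=\alpha\beta\,(|\xi|^2-1)$ and $\|[P,\chi_\Sigma]w\|\le C\hbar$. Therefore, by \eqref{eq:PK}, with errors measured in $L^2$,
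\[
(\hbar D_1-\rho(\hbar D'))v=\alpha(\hbar D)B(\widetilde F-Kw)+O(\hbar)=\alpha(\hbar D)B\widetilde F-K'v+O(\hbar).
\]
As $\supp\chi_\Sigma$ is away from $\supp W$, we have $B\widetilde F=\kappa f^I-\kappa BSGf^I+O(\hbar)$. This proves \eqref{eq:oneway}, with $f_1=-\kappa\alpha(\hbar D)BSGf^I$.

Let $\mathsf N_*:=\sup\mathsf N$, which is finite because $v$ is band limited. Pair \eqref{eq:oneway} with $1_{\zeta<\zeta_0}v$ and take imaginary parts. The term $\hbar D_1$ gives $-\frac\hbar2\mathsf N(\zeta_0)^2$, and $\rho(\hbar D')$ gives zero. Since $K'$ is self-adjoint and $\cO(\e)$, it contributes at most
\[
|\la K'1_{\zeta>\zeta_0}v,1_{\zeta<\zeta_0}v\ra|\le C\e\|\la\zeta-\zeta_0\ra^{-1}v\|^2\le C\e\hbar\mathsf N_*^2 .
\]
The right-hand side of \eqref{eq:oneway} contributes at most $C\hbar^{1/2}\|\la\zeta\ra^{-2}1_{\zeta<\zeta_0}v\|+C\hbar\|1_{\zeta<\zeta_0}v\|$. Hence
\[
\mathsf N(\zeta_0)^2\le C\big(\e\mathsf N_*^2+\la\min(\zeta_0,0)\ra^{-1}\mathsf N_*+\|1_{\zeta<\zeta_0}v\|\big).
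\]
Since $\|v\|\le C$, this gives first $\mathsf N_*\le C$ and then \eqref{eq:upstream}.

For \eqref{eq:pair}, use $Lf^I=B^*Lf^I+O(\hbar^{3/2})$ for the first equality. The second follows from $\|\la\zeta\ra\alpha(\hbar D)Lf^I\|\le C\delta\hbar^{1/2}$ and $\|\la\zeta\ra^{-1}v\|\le C\hbar^{1/2}\mathsf N_*$.
\end{proof}

\begin{lemma}\label{lem:apriori}
With the weight $\omega:=\sqrt W+\hbar$,
\begin{gather}
\|F\|+\|\omega u_h\|\le C\hbar^{1/2},\qquad\|\omega(w-u_h)\|\le C\e\hbar^{1/2},\label{eq:abs}\\
\|\Lambda^{1/2}w\|\le C\hbar^{1/2},\qquad\|\hbar\partial_tw\|_{L^2(\Gamma)}\le C.\label{eq:layer}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:wu}, $\la f^I,u_h\ra=\la f^I,w\ra-\la SGf^I,w\ra-\la Gf^I,F\ra$. The first two terms are $O(\hbar)$ by \eqref{eq:pair} with $L=\beta(\hbar D)$ and $L=SG\beta(\hbar D)$. The third is $O(\hbar)$ because $\|f^I\|\le C\hbar^{1/2}$ and $\|WGf^I\|=O(\hbar^\infty)$. Taking $v_h=u_h$ in the Galerkin equations gives
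\begin{equation}\label{eq:energy}
\|\sqrt Wu_h\|^2+\hbar\Im z\,\|\sqrt nu_h\|^2=\Im\la u_h,\kappa f^I+f_0\ra\le C\hbar .
\end{equation}
This proves the first bound in \eqref{eq:abs}. The second follows from \eqref{eq:wu} and \eqref{eq:schur}.

Let $\chi\in C_c^\infty(\mathcal N)$ equal $1$ near $\Gamma$. In $\Omega_+$ we have $(P+K)\chi w=\chi\widetilde F+[P+K,\chi]w$. This is $O(\hbar)$ in $L^2$, by Lemma \ref{lem:comm}(c) and because $\mathcal N$ is away from $\Sigma$ and $\supp W$. Lemma \ref{lem:morawetz} then gives the trace bound and $\|\la y\ra^{-2}\chi w\|\le C\hbar^{1/2}$. Since $\Lambda\le C(\hbar+W+\chi^2\la y\ra^{-4})$ on $\Omega$, \eqref{eq:layer} follows.
\end{proof}

\section{Defect measures of Galerkin solutions}\label{sec:measure}

The aim of this section is the following result.

\begin{proposition}\label{prop:main}
Under Assumption \ref{ass:seq}:
\begin{enumerate}
\item[(a)] If the problem is nontrapping and $\kappa_0=0$, then $\|u_h\|\to0$.
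\item[(b)] If the problem has finite contact, and either it is nontrapping or $\gamma>0$, then $\cI_\phi(u_h)\to|\kappa_0|^2\cI^\gamma_\phi$ and $\cP_\phi(u_h)\to|\kappa_0|^2\cP^\gamma_\phi$.
\end{enumerate}
\end{proposition}

It suffices to show that every subsequence has a further subsequence with these limits. We may therefore assume that $w$ has a defect measure $\mu\geq0$ on $T^*\R^d$, so that $\la\Op(q)w,w\ra\to\mu(q)$ for $q\in C_c^\infty$ \cite[Chapter 5]{Zw}. By \eqref{eq:layer} we may also assume that $\hbar\partial_tw|_\Gamma$ has a defect measure $\mu_\partial\ge0$ on $T^*\Gamma$. By \eqref{eq:basic}, $\mu$ is also the defect measure of $u_h$.

\subsection{The transport equation}

By \eqref{eq:PK} and \eqref{eq:abs}, $\|Pw\|_{L^2(\Omega)}\to0$. Also $\|\Lambda^{1/2}(F+Su_h)\|\to0$, so by Lemma \ref{lem:decay} the $H^1_k$ norm of $w$ on the $\hbar$-neighbourhood of $\partial\Omega$ tends to zero. Splitting a test function with a cutoff to this neighbourhood shows that $Pw\to0$ in $H^{-1}_k(\R^d)$.

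By ellipticity, it follows that $\supp\mu\subset\cS$, and that $(1-\theta(\hbar D))w\to0$ in $H^1_k(\R^d)$ if $\theta\in C_c^\infty$ equals $1$ on a large ball. Consequently, quadratic forms in $w$ and $\hbar\nabla w$ converge to the integrals of their symbols against $\mu$. In particular $\cI_\phi(u_h)\to\mu(\phi)$. By \eqref{eq:abs}, $\mu$ is supported in $\{|x|\le R_1\}$.

Near $\Gamma$ we use normal coordinates $(t,\hat x)$ for the metric $A^{-1}$, with dual variables $(\tau,\hat\xi)$. In these coordinates
\[
\sfp=\tau^2-r(t,\hat x,\hat\xi),\qquad H_\sfp=2\tau\partial_t+(\partial_tr)\partial_\tau-\partial_{\hat\xi}r\cdot\partial_{\hat x}+\partial_{\hat x}r\cdot\partial_{\hat\xi}.
\]
We use symmetric test operators $Q$, with real principal symbol $q$, of three types.
\begin{enumerate}
\item[(I)] $Q\in\cK(1)$ is a quantisation of $q\in C_c^\infty(T^*\Omega)$, with kernel compactly supported in $\Omega\times\Omega$.
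\item[(II)] $Q$ is multiplication by a smooth function $q(x)$ that vanishes near $\overline{B_{R_0}}\cup\Sigma$.
\item[(III)] $Q=Q_0+Q_1\hbar D_t$ is supported in a boundary chart, where $Q_0,Q_1$ are tangential pseudodifferential operators with compactly supported symbols $q_0,q_1$ depending on $(t,\hat x,\hat\xi)$. Here $q=q_0+q_1\tau$.
\end{enumerate}

\begin{lemma}\label{lem:transport}
For $Q$ of type (I) or (II),
\begin{equation}\label{eq:trI}
\mu(H_\sfp q)=2\gamma\mu(nq)+\lim\frac2\hbar\Big(\la Q\sqrt Wu_h,\sqrt Wu_h\ra+\Im\la\kappa Qf^I,w\ra\Big),
\end{equation}
and the last term is negligible if $q$ vanishes near $T^*_\Sigma\R^d$. For $Q$ of type (III),
\begin{equation}\label{eq:trIII}
\mu(H_\sfp q)=2\gamma\mu(nq)-\mu_\partial(q_1|_{t=0}).
\end{equation}
\end{lemma}

\begin{proof}
In each case $Qw$ vanishes outside $\overline\Omega$ and is bounded in $L^2$. So \eqref{eq:PK} gives
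\[
2\hbar^{-1}\Im\la Pw,Qw\ra_\Omega+2\hbar^{-1}\Im\la Kw,Qw\ra=2\hbar^{-1}\Im\la\widetilde F,Qw\ra .
\]

\emph{The term with $P$.} For types (I) and (II) this tends to $\mu(H_\sfp q)$. For type (III), Green's formula and $w|_\Gamma=0$ show that it equals
\[
\big\la i\hbar^{-1}[P,Q]w,w\big\ra_\Omega+\Re\la Q_1\hbar\partial_tw,\hbar\partial_tw\ra_\Gamma .
\]
Here $i\hbar^{-1}[P,Q]$ is a polynomial of degree two in $\hbar D_t$ with bounded tangential coefficients. After one integration by parts in $t$, the expression therefore tends to $\mu(H_\sfp q)+\mu_\partial(q_1|_{t=0})$, as in \cite{GL,GSW}.

\emph{The term with $K$.} For types (I) and (II), Lemma \ref{lem:comm} and \eqref{eq:layer} give
\[
2|\Im\la Kw,Qw\ra|=|\la[K,Q]w,w\ra|\le C\e\|\Lambda^{1/2}w\|^2\le C\e\hbar .
\]
For type (III), let $\Theta=\theta(\hbar D)$, with $\theta\in C_c^\infty$ real and equal to $1$ near $\supp\psi$. The composition of $Q$ with a compactly microlocalised operator is a compactly microlocalised pseudodifferential operator. Hence $SQ(1-\Theta)=O(\hbar^\infty)$, and $\Theta Q\Theta$ lies in $\cK(1)$ up to an $O(\hbar^\infty)$ error. Thus $\la Kw,Qw\ra=\la Kw,\Theta Q\Theta w\ra+O(\hbar^\infty)$, and the previous bound applies. In all cases the term tends to zero.

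\emph{The term with $\widetilde F$.} The part $f_0$ of $F$ contributes $o(1)$, and $\hbar znu_h$ contributes $2\gamma\mu(nq)+o(1)$. For type (III), the other two parts are negligible, since $Q$ is supported away from $\Sigma$ and $\supp W$. For types (I) and (II), the bounds \eqref{eq:abs} and \eqref{eq:schur} and the estimate $\|[\sqrt W,Q]\|\le C\hbar$ give
\[
\la(I-SG)Wu_h,Qw\ra=\la Q\sqrt Wu_h,\sqrt Wu_h\ra+o(\hbar).
\]
Finally, $\la QSGf^I,w\ra=o(\hbar)$. For type (I) this is \eqref{eq:pair} with $L=QSG\beta(\hbar D)\in\cK(\e)$, and for type (II) it follows from the supports.
\end{proof}

\begin{lemma}[Nothing comes in from the absorbing layer]\label{lem:incoming}
The measure $\mu$ vanishes near every point $(x,\xi)$ such that the half-line $\{x-s\xi:s\ge0\}$ misses $\overline{B_{R_0}}\cup\Sigma$. Also $\mu(\{|x|=R_1\})=0$.
\end{lemma}

\begin{proof}
Let $q\geq0$ be of type (I) and supported away from $\overline{B_{R_0}}\cup\Sigma$. Then $\mu(H_\sfp q)\ge0$, by \eqref{eq:trI}, \eqref{eq:abs}, and the sharp G\aa rding inequality. So, with $\varphi^0_s(x,\xi):=(x+2s\xi,\xi)$, the function $s\mapsto\mu(q\circ\varphi^0_s)$ is nondecreasing for as long as $q\circ\varphi^0_s$ is of the same kind.

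It is enough to consider $|x|\le R_1$ and $|\xi|=1$. If $q$ is supported near such a point as in the statement, then for some $s>0$ the support of $q\circ\varphi_s^0$ lies in $\{R_1<|x|<\Rtr\}$, where $\mu=0$. Hence $\mu(q)=0$.

The same monotonicity gives $\mu(\mathcal Y)\le\mu(\varphi^0_{-s}\mathcal Y)$ for $\mathcal Y=\{|x|=R_1,\ |\xi|=1\}$ and small $s\geq0$. Integrate this in $s$. The right-hand side integrates to zero by Fubini's theorem, because a line meets a sphere at most twice.
\end{proof}

Let $\sigma$ be the measure defined by $\sigma(q):=2\int q\big((-\Rs,x'),e_1\big)|b(x')|^2dx'$.

\begin{lemma}[The source launches the correct wave]\label{lem:inject}
For $Q$ of type (I),
\[
2\hbar^{-1}\Im\la\kappa Qf^I,w\ra\to-|\kappa_0|^2\sigma(q).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:incoming}, $\mu=0$ on $\{x_1<-\Rs,\ \xi_1>0\}$. Also $\|1_{|x_1+\Rs|<\delta}v\|^2\le C\delta$, since $\sup\mathsf N\le C$. Together these give $\|1_{\zeta<0}v\|\to0$.

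As a function of $(\zeta,x')$, $v$ is bounded in $L^\infty(\R;L^2(\R^{d-1}))$. Let $v_0$ be a weak-$*$ limit point. By \eqref{eq:upstream}, $v_0(\zeta,\cdot)\to0$ in $L^2$ as $\zeta\to-\infty$. We pass to the limit in \eqref{eq:oneway} against a fixed test function of $(\zeta,x')$. The terms $K'v$, $f_1$, $f_2$ disappear, and $\rho(\hbar D')$ is replaced by $\rho(0)=1$. Thus
\[
(D_\zeta-1)v_0=\kappa_0\,b(x')\,\alpha(D_\zeta,0)g .
\]
The only solution that vanishes as $\zeta\to-\infty$ has Fourier transform in $\zeta$ equal to
\[
\kappa_0\,b(x')\,\alpha(\xi_1,0)\,\widehat g(\xi_1)\,(\xi_1-1-i0)^{-1}.
\]
In the same variables, $\alpha(\hbar D)Qf^I$ converges in $L^2(\la\zeta\ra^2d\zeta\,dx')$ to $b(x')\,\alpha(D_\zeta,0)\,q((-\Rs,x'),(D_\zeta,0))g$. By \eqref{eq:pair} and Parseval's identity,
\[
\hbar^{-1}\la\kappa Qf^I,w\ra\to\frac{|\kappa_0|^2}{2\pi}\iint|b(x')|^2\,\frac{q((-\Rs,x'),(\xi_1,0))\,|\widehat g(\xi_1)|^2}{(\xi_1+1)(\xi_1-1+i0)}\,d\xi_1\,dx' .
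\]
Now use $\Im(\xi_1-1+i0)^{-1}=-\pi\delta(\xi_1-1)$ and $|\widehat g(1)|=2$.
\end{proof}

\subsection{Propagation at the boundary}

The hyperbolic and diffractive parts of $\cS$ are
\[
\mathcal H:=\{t=0,\ \tau^2=r>0\},\qquad\mathcal G_d:=\{t=\tau=r=0,\ \partial_tr>0\}.
\]
Let $\cS':=\cS\setminus(\mathcal H\cup\mathcal G_d)$.

\begin{lemma}\label{lem:nomass}
The measure $\mu$ is carried by $\cS'$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R;[0,1])$ equal $1$ near $0$, and let $q_*(\hat x,\hat\xi)\geq0$ be smooth and compactly supported in a chart. We apply \eqref{eq:trIII} to two symbols, and let $\delta\to0$ using dominated convergence and $\tau^2=r$ on $\supp\mu$.

The first symbol is $q=\tau t\chi(t/\delta)q_*$. Here $q_1|_{t=0}=0$, and we get $\mu(\tau^2q_*1_{t=0})=0$. So $\mu(\mathcal H)=0$.

The second is $q=\tau\chi(t/\delta)\chi(r/\delta)q_*$. Here $q_1\geq0$, and $H_\sfp r=2\tau\partial_tr$. The terms of $H_\sfp q$ in which a cutoff is differentiated carry the factor $\tau^2/\delta=r/\delta$; they are bounded and tend to zero pointwise. We get $\mu(q_*\partial_tr\,1_{t=r=0})\le0$. Choosing $q_*$ supported where $\partial_tr|_{t=0}>0$ gives $\mu(\mathcal G_d)=0$.
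\end{proof}

We now glue together the two points of $\mathcal H$ that are related by reflection. Let $\vartheta\in C_c^\infty(\mathcal N;[0,1])$ equal $1$ on $\Gamma$ and nowhere else, and define
\[
j(x,\xi):=\big(x,\ \xi-\vartheta(x)(A\nabla t\cdot\xi)\nabla t\big).
\]
In normal coordinates, $j$ replaces $\tau$ by $(1-\vartheta)\tau$. On $\cS$ it identifies reflected pairs and nothing else, so we may regard $\varphi_s$ as acting on the closed set $j(\cS)$. Let $\mathsf H:=n^{-1}H_\sfp$. Define a bounded Borel vector field $\mathbf H$ on $\R^{2d}$ by $\mathbf H\circ j=dj(\mathsf H)$ on $\cS'$, and $\mathbf H=0$ off $j(\cS')$.

\begin{lemma}\label{lem:compressed}
For $\Phi\in C^1_c(B_{R_1}\times\R^d)$,
\begin{equation}\label{eq:compressed}
\int\mathsf H(\Phi\circ j)\,n\,d\mu=-|\kappa_0|^2\sigma(\Phi)+2\gamma\int(\Phi\circ j)\,n\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
The measures involved have compact support. By $C^1$ approximation and a partition of unity, we may assume that $\Phi$ is a polynomial in $\xi$ with smooth coefficients, supported either in $\Omega\cap B_{R_1}$ or in a boundary chart. In the first case, insert a cutoff in $\xi$ and use \eqref{eq:trI} and Lemma \ref{lem:inject}.

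In the second case, $\Phi\circ j$ is a polynomial in $\tau$ that does not depend on $\tau$ when $t=0$. Dividing it by $\tau^2-r$ leaves a remainder $q_0+q_1\tau$ with $q_1|_{t=0}=0$. Multiples of $\sfp$ do not contribute to either side of \eqref{eq:compressed}. So, after inserting a cutoff in $\hat\xi$, the claim is \eqref{eq:trIII}.
\end{proof}

\begin{lemma}\label{lem:rays}
Suppose that a Lipschitz curve lies in $j(\cS')$, and has velocity $\mathbf H$, at almost every time. Then it is the image under $j$ of a ray.
\end{lemma}

\begin{proof}
The curve lies in $j(\cS)$ at all times, and it is a bicharacteristic while $t>0$. Suppose that $t(0)=0$, and reparametrise so that $\mathsf H$ becomes $H_\sfp$. The functions $t,\hat x,\hat\xi$ are Lipschitz, and almost everywhere
\[
\dot t=2\tau,\qquad\dot{\hat x}=-\partial_{\hat\xi}r,\qquad\dot{\hat\xi}=\partial_{\hat x}r,\qquad\tau^2=r,\qquad\dot r=(\partial_tr)\,\dot t .
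\]
In particular $\hat x$ and $\hat\xi$ are $C^1$.

Suppose first that, at time $0$, either $r>0$, or $r=0$ and $\partial_tr>0$. Then $\cS'$ has no boundary points nearby, so $t>0$ at almost all nearby times. On a nearby interval where $t>0$, the function $t$ is strictly monotone in the first case and strictly convex in the second. It therefore cannot vanish at both ends of the interval, and so $0$ is an isolated zero of $t$. In the first case the curve undergoes a transversal reflection. In the second, $\tau\to0$ from both sides, and the curve is the bicharacteristic through the diffractive point.

Suppose finally that $r=0$ and $\partial_tr\le0$ at time $0$. Integrating $\dot r=(\partial_tr)\dot t$ by parts gives $\tau(s)^2=r(s)\le C|s|\sup t$, with the supremum over times between $0$ and $s$. Since $\sup t\le2|s|\sup|\tau|$, we get $\tau=O(s^2)$ and $t=O(|s|^3)$. So the curve is differentiable at $0$, with $\dot t=\dot\tau=0$; that is, its derivative is the gliding vector field.

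These are the conditions that define a generalised bicharacteristic in \cite[Definition 24.3.7]{Ho}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

We use the superposition principle \cite[Theorem 8.2.1]{AmGS} in the following form. Let $\mathbf H$ be a bounded Borel vector field on a Euclidean space. Let $(\nu_s)_{0\le s\le\mathsf T}$ be a weakly continuous family of finite positive measures, of constant mass, with $\partial_s\nu_s+\operatorname{div}(\mathbf H\nu_s)=0$. Then there is a finite positive measure on Lipschitz curves, carried by curves that have velocity $\mathbf H$ at almost every time, whose image under evaluation at time $s$ is $\nu_s$.

Choose $R'<R_1$ with $\overline{B_{R_0}}\cup\Sigma\subset B_{R'}$. Let $\chi\in C_c^\infty(B_{R_1};[0,1])$ be radial, radially nonincreasing, and equal to $1$ near $\overline{B_{R'}}$. Put
\[
\nu:=j_*(\chi n\mu),\qquad\sigma_+:=|\kappa_0|^2\sigma,\qquad\sigma_-:=-(H_\sfp\chi)\mu .
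\]
By Lemma \ref{lem:incoming}, $\sigma_-$ is carried by $\{|x|>R',\ x\cdot\xi>0\}$, and so $\sigma_-\geq0$. By Lemma \ref{lem:nomass}, and Lemma \ref{lem:compressed} applied to $\chi\Phi$,
\[
\operatorname{div}(\mathbf H\nu)=\sigma_+-\sigma_--2\gamma\nu .
\]
For $0\le s\le\mathsf T$ define
\[
\nu_s:=e^{2\gamma s}\nu+\int_s^{\mathsf T}e^{2\gamma s'}(\varphi^0_{s-s'})_*\sigma_+\,ds'+\int_0^se^{2\gamma s'}(\varphi^0_{s-s'})_*\sigma_-\,ds' .
\]
The two integrals are carried by straight half-lines outside $B_{R_0}$, running backwards from $\Sigma$ and forwards from $\supp\nabla\chi$ respectively. Differentiating shows that $\partial_s\nu_s+\operatorname{div}(\mathbf H\nu_s)=0$. The supports lie in a fixed compact set, so the mass is constant.

Each $\nu_s$ is carried by $j(\cS')$. By Fubini's theorem, almost every curve given by the superposition principle lies in $j(\cS')$ at almost every time. By Lemma \ref{lem:rays}, it is a ray.

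(a) Here $\sigma_+=0$, so the curves start over $B_{R_1}$. If $\mathsf T$ is the escape time, they all end outside $\overline{B_{R_1}}$. Since $\nu\le\nu_{\mathsf T}$, we get $\nu=0$. As $R'<R_1$ can be arbitrarily close to $R_1$, Lemma \ref{lem:incoming} gives $\mu=0$. Therefore $\|u_h\|^2\to\mu(1)=0$.

(b) Rays are unique, so $\nu_{\mathsf T}=(\varphi_{\mathsf T})_*\nu_0$. Restricted to $\{|x|<R'\}$, this says that
\[
\nu=e^{-2\gamma\mathsf T}(\varphi_{\mathsf T})_*\nu+\int_0^{\mathsf T}e^{-2\gamma s}(\varphi_s)_*\sigma_+\,ds .
\]
As $\mathsf T\to\infty$, the first term on the right tends to zero on this set, either because $\gamma>0$ or because the problem is nontrapping. Letting $R'\to R_1$ and using Lemma \ref{lem:incoming},
\begin{equation}\label{eq:mu}
j_*(n\mu)=|\kappa_0|^2\,1_{|x|<R_1}\int_0^\infty e^{-2\gamma s}(\varphi_s)_*\sigma\,ds .
\end{equation}
A ray that leaves $B_{R_1}$ does not return. So testing \eqref{eq:mu} with $\phi/n$ gives $\mu(\phi)=|\kappa_0|^2\cI^\gamma_\phi$.

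Neither $\cP_\phi$ nor $\cP^\gamma_\phi$ depends on the values of $\phi$ in $B_{R_1}$, so we may assume that $\phi$ is of type (II). Then \eqref{eq:trI} and \eqref{eq:mu} give
\[
2\lim\cP_\phi(u_h)=\int(\mathsf H\phi-2\gamma\phi)\,n\,d\mu=2|\kappa_0|^2\int|b(x')|^2\int_0^{s_*}\frac d{ds}\Big(e^{-2\gamma s}\phi(x(s;x'))\Big)ds\,dx' .
\]
The right-hand side equals $2|\kappa_0|^2\cP^\gamma_\phi$. \qed

\begin{remark}
Formula \eqref{eq:mu} identifies the whole phase-space measure. Theorem \ref{thm:int} therefore also holds for other quadratic quantities, such as $\int\phi|\hbar\nabla u|^2$ and the energy flux $\int\phi\Im(\overline u\,\hbar A\nabla u)$.
\end{remark}

\section{Proofs of the main results (Theorems \ref{thm:stab}, \ref{thm:int}, and \ref{thm:trap})}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:stab}}

We claim that there are $k_0,c,C$ such that every Galerkin solution with $k\geq k_0$ and $hk\le c$ satisfies $\|u_h\|\le Ck\|f\|$. Otherwise there is a sequence with $k\to\infty$, $hk\to0$, $\|u_h\|=1$, and $\|f\|=o(\hbar)$. This sequence satisfies Assumption \ref{ass:seq} with $\kappa=z=0$, and contradicts Proposition \ref{prop:main}(a).

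The claim gives uniqueness, and hence existence. Taking the real part of $a(u_h,u_h)=\la f,u_h\ra$ then gives \eqref{eq:stab}. The same argument with $\cV_h=H^1_0(\Omega)$, together with the Fredholm alternative, shows that $u$ exists and is unique for large $k$.

For \eqref{eq:error} we use the duality argument of \cite{GS}. The form $a^\sharp:=a+\la S\cdot,\cdot\ra$ has real part $\ta$, and so is coercive. Let $u^\sharp\in\cV_h$ be the $a^\sharp$-projection of $u$, and let $\varrho:=u-u^\sharp$. By C\'ea's lemma, $\|\varrho\|_{H^1_k}\le C\min_{v_h}\|u-v_h\|_{H^1_k}$. By elliptic regularity, the adjoint problems for $a^\sharp$ with data $\varrho$ and $S^2\varrho$ have solutions bounded by $C\|\varrho\|$ in $H^2_k$ and by $C\|S\varrho\|$ in $H^{p+1}_k$, respectively. The Aubin--Nitsche argument therefore gives
\[
\|\varrho\|\le Chk\|\varrho\|_{H^1_k},\qquad\|S\varrho\|\le C(hk)^p\|\varrho\|_{H^1_k}.
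\]
For $v_h\in\cV_h$ we have $a(u_h-u^\sharp,v_h)=a(\varrho,v_h)=-\la S\varrho,v_h\ra$. Thus \eqref{eq:stab} gives $\|u_h-u^\sharp\|_{H^1_k}\le Ck\|S\varrho\|$, and \eqref{eq:error} follows from the triangle inequality. \qed

\subsection{Proof of Theorem \ref{thm:int}}

Take any sequence with $k\to\infty$ and $hk\to0$. By Theorem \ref{thm:stab}, $u_h$ eventually exists. If $\|u_h\|\to\infty$ along a subsequence, then $u_h/\|u_h\|$ satisfies Assumption \ref{ass:seq} with $\kappa=\|u_h\|^{-1}\to0$, contradicting Proposition \ref{prop:main}(a). So $\|u_h\|$ is bounded, and Proposition \ref{prop:main}(b) with $\kappa=1$ and $z=0$ gives the stated limits. The same argument applies to $u$. Since the sequence was arbitrary, $k_0$ and $c$ exist. \qed

\subsection{Proof of Theorem \ref{thm:trap}}

As in \eqref{eq:energy}, a solution of the homogeneous problem with $\Im z>0$ is zero. By analytic Fredholm theory, $u_h^z$ is meromorphic in $z\in\mathbb C$ and holomorphic for $\Im z>0$, and the problem is uniquely solvable outside a discrete set. This includes the case $\cV_h=H^1_0(\Omega)$. It therefore suffices to show that
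\begin{equation}\label{eq:goal}
\int_0^1|\cP_\phi(u_h^\lambda)-\cP^0_\phi|\,d\lambda\to0
\end{equation}
along every sequence with $k\to\infty$ and $hk\to0$.

Fix $0<\gamma\le1$, and let $z=\lambda_0+i\gamma$ with $\lambda_0\in[0,1]$. Normalising as in the previous proof, and using Proposition \ref{prop:main}(b) with $\kappa_0=0$ and $\phi=1$, we see that $\|u_h^z\|$ is bounded. Proposition \ref{prop:main}(b) then gives
\begin{equation}\label{eq:complex}
\cP_\phi(u_h^z)\to\cP^\gamma_\phi,\qquad\gamma\|\sqrt nu_h^z\|^2\to\gamma\,\cI_n^\gamma=\int|b|^2\big(1-e^{-2\gamma s_*}\big)dx'=:\delta(\gamma).
\end{equation}
These limits are uniform in $\lambda_0$, because $z$ may vary along the sequence. Since $s_*<\infty$ almost everywhere, $\delta(\gamma)\to0$ as $\gamma\to0$. Also $|\cP^\gamma_\phi-\cP^0_\phi|\le C\delta(\gamma)$.

We pass to real frequencies by a Hardy-space argument, in the spirit of Kato's theory of smooth operators \cite{Ka}. Let $J(z):=(kW)^{1/2}u_h^z$. Taking $u_h^z$ as test function gives, for $\Im z>0$,
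\[
\|J(z)\|^2+\Im z\,\|\sqrt nu_h^z\|^2=k\Im\la u_h^z,f^I\ra .
\]
The right-hand side is harmonic, so $\|J\|^2$ has a harmonic majorant. Therefore $J$ is the Poisson integral of its boundary values $J(\lambda)$, and the Poisson integral of $\|J(\lambda)\|^2$ is the least harmonic majorant of $\|J\|^2$. (This is the theory of $H^2$ of the disc \cite{Du}, transported by a conformal map and applied to each coordinate of $J$ in an orthonormal basis.) With $\mathsf P_z(\lambda):=\gamma\pi^{-1}((\lambda-\lambda_0)^2+\gamma^2)^{-1}$, it follows that
\[
\int_\R\mathsf P_z(\lambda)\|J(\lambda)-J(z)\|^2d\lambda=\int_\R\mathsf P_z(\lambda)\|J(\lambda)\|^2d\lambda-\|J(z)\|^2\le\gamma\|\sqrt nu_h^z\|^2 .
\]

Now $\cP_\phi(u_h^z)=\la\phi J(z),J(z)\ra$, and $\lim\|J(z)\|^2=\cP^\gamma_1\le\int|b|^2$. By the Cauchy--Schwarz inequality and \eqref{eq:complex},
\[
\limsup\ \sup_{\lambda_0\in[0,1]}\int_\R\mathsf P_z(\lambda)\,|\cP_\phi(u_h^\lambda)-\cP^0_\phi|\,d\lambda\le C\big(\delta(\gamma)+\delta(\gamma)^{1/2}\big),
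\]
with $C$ independent of $\gamma$. For $\lambda\in[0,1]$ we have $\int_0^1\mathsf P_z(\lambda)\,d\lambda_0\ge\pi^{-1}\arctan(1/\gamma)\geq\frac14$. Integrating in $\lambda_0$ and then letting $\gamma\to0$ proves \eqref{eq:goal}. \qed

\end{document}
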